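\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf{R}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\so}{\mathfrak{so}(3,1)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{Notes}{Notes}

\begin{document}
\title[Hyperbolic polyhedra and their dihedral angles]
{Convex hyperbolic polyhedra are determined by their dihedral angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex polyhedron of finite volume in $\h^3$ is determined
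up to isometry by its combinatorial type and its dihedral angles. The
vertices may be finite or ideal, and of any valence. This extends Rivin's
uniqueness theorem for ideal polyhedra, and settles the hyperbolic form of
a problem raised by Stoker in 1968.
\end{abstract}
\maketitle

In 1968, J.~J. Stoker \cite{St} asked how far the dihedral angles of a
convex polyhedron determine its shape. In hyperbolic space the question
takes the following form:

\begin{quote}
Are two convex polyhedra in $\h^3$ with the same combinatorial type and the
same dihedral angles necessarily congruent?
\end{quote}

The answer was known to be yes in several special cases. Andreev \cite{An}
treated polyhedra without obtuse angles. The announcement of Hodgson, Rivin
and Smith \cite{HRS} contains two more. Its Theorems 1 and 2, proved in
\cite{Ri}, parametrize ideal polyhedra by their dihedral angles. Its
Theorem 4, proved in \cite{HR}, says that a compact polyhedron is determined
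by the metric of its Gauss image; see \cite{Ro} for finite volume. That
answers the question when all vertices are trivalent, but at a vertex of
higher valence the Gauss image also records the face angles. Bao and Bonahon
\cite{BB} settled the hyperideal case.

For general compact polyhedra the best result has been local: dihedral
angles are local coordinates, by work of Mazzeo and Montcouquiol
\cite{MM,Mo} and of Weiss \cite{We}. Belletti \cite{Be2} showed that the
global statement would follow from a volume conjecture for quantum
invariants, and pointed out that even the local statement was unknown when
some vertices are ideal. In Euclidean space the dihedral angles determine
the face angles (Wang and Xie \cite{WX}; see \cite{Wi} and the references
there for polyhedral arguments). In the sphere there are counterexamples,
due to Schlenker \cite{Sc}.

Here we answer the question in full. A \emph{polyhedron} will be the convex
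hull of finitely many points of $\h^3$ and its sphere at infinity, assumed
to have nonempty interior.

\begin{Theorem}\label{main}
Let $P$ and $Q$ be polyhedra in $\h^3$. Every combinatorial equivalence
from $P$ to $Q$ that preserves dihedral angles is induced by an isometry.
\end{Theorem}

In the Klein model, $P$ is a convex Euclidean polyhedron in the closed unit
ball. The edges of every nearby Euclidean polyhedron of the same type still
meet $\h^3$, so its hyperbolic dihedral angles are defined even if some
vertices have left the ball.

\begin{Theorem}\label{local}
On the space of Euclidean polyhedra with the combinatorial type of $P$, the
derivative at $P$ of the hyperbolic dihedral angles is surjective. Its
kernel consists of the infinitesimal isometries of $\h^3$.
\end{Theorem}

\begin{Notes}
For compact $P$, Theorem \ref{local} is the result of \cite{MM,Mo,We}; we
do not use their work in the proof. Finite volume is needed in
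Theorem \ref{main}: the infinite prisms over right-angled hexagons all have
the same angles. Hyperideal vertices are covered whenever truncation along
their polar planes produces a polyhedron of the usual truncated type.
We do not describe which angles occur. In contrast with the ideal case, they
need not form a convex set \cite{Di}.
\end{Notes}

\subsection*{Skeleton of proof}
The usual continuity method fails because edges and faces collapse when the
angles are varied. We therefore bevel $P$ and $Q$ into simple polyhedra of
one fine combinatorial type, and replace each exterior angle $\theta$, at an
edge of length $l$, by the \emph{relaxed angle} $\theta(1+1/l)^{1/p}$ with
$p$ large. An estimate proved in \S\ref{sec-def} shows that relaxed angles
are local coordinates. While they increase, nothing collapses, and the only
possible degeneration is a long thin neck. A path from $P$ to $Q$ gives a
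loop of angles. In \S\ref{sec-rig} we contract this loop by increasing the
relaxed angles without ever creating a neck, and the contraction lifts to
polyhedra.

\section{Deformations of hyperbolic polyhedra}\label{sec-def}

We use the hyperboloid model, with Minkowski product $\ip{\cdot}{\cdot}$. A
polyhedron $R$ is given by inequalities $\ip{\nu_i}{x}\le0$, where $\nu_i$
is the outward unit normal of the face $F_i$. An edge $e=F_i\cap F_j$ has
length $l_e$ and \emph{exterior} dihedral angle $\theta_e$, with
$\cos\theta_e=\ip{\nu_i}{\nu_j}$. If $\mu_i$ is the outward conormal of
$F_i$ along $e$, then $\nu_j=\cos\theta_e\,\nu_i+\sin\theta_e\,\mu_i$.

A \emph{variation} of $R$ is a family of vectors $\dot\nu_i\perp\nu_i$. No
condition is imposed at the vertices. It is \emph{trivial} if
$\dot\nu_i=\Omega\nu_i$ for a single $\Omega\in\so$. The normal velocity of
$F_i$ is $f_i(x)=-\ip{\dot\nu_i}{x}$. With the gradient and Laplacian of the
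face, we have $\dot\nu_i=f_ix-\nabla f_i$ and $\Delta f_i=2f_i$, and
\begin{equation}\label{thetadot}
\dot\theta_e=-\ip{\dot\nu_i}{\mu_i}-\ip{\dot\nu_j}{\mu_j}
=\partial_{\mu_i}f_i+\partial_{\mu_j}f_j .
\end{equation}
We drop the index $i$ in integrals over $\partial R$. Green's formula gives,
for $\chi\in C_c^\infty(\h^3)$,
\begin{equation}\label{green}
\sum_e\dot\theta_e\int_e\chi=\int_{\partial R}(2\chi f+\nabla\chi\cdot\nabla f)
=\int_{\partial R}\bigl(2\chi f-\ip{\nabla\chi}{\dot\nu}\bigr).
\end{equation}

For numbers $a_i,a_j$, or vectors in a space with a scalar product, put
\[
q_e(a)=\frac{2\,a_i\cdot a_j-\cos\theta_e\,(a_i\cdot a_i+a_j\cdot a_j)}{\sin\theta_e}.
\]
A tangent vector $Y$ at a point of $e$ satisfies
\begin{equation}\label{edge}
(Y\cdot\nu_i)(Y\cdot\mu_i)+(Y\cdot\nu_j)(Y\cdot\mu_j)=q_e(Y\cdot\nu).
\end{equation}
Each $x\in\h^3$ defines a positive definite product
$G_x(a,b)=\ip ab+2\ip ax\ip bx$ on Minkowski space. For compact $R$ let
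\[
B(\dot\nu)=\sum_e\int_e q_e^{G}(\dot\nu),\qquad
\|\dot\nu\|^2=\min_{\Omega\in\so}\int_{\partial R}
G(\dot\nu-\Omega\nu,\dot\nu-\Omega\nu),
\]
where $q_e^G$ is computed with $G_x$ at the point $x\in e$.

We need three analytic facts.

(A) On a compact polyhedron, an $L^2$ vector field with divergence and curl
in $L^2$, and with zero normal trace or zero tangential trace, lies in
$H^1$. This holds in every bounded Euclidean Lipschitz domain with a uniform
exterior ball condition \cite{Mi}. A polyhedron containing the origin of the
Poincar\'e model is such a domain, and the conformal factor does not affect
the statement.

(B) A compactly supported $H^1$ field with zero normal (or tangential) trace
is an $H^1$ limit of smooth fields that satisfy the same condition and
vanish near the edges. Indeed, one may first truncate it to a bounded field,
then apply logarithmic cutoffs around the edges, and finally smooth its
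components in frames adapted to the faces.

(C) There is a partition of unity $(\rho_e)$ on $R$, smooth away from the
vertices, such that $\rho_e$ vanishes on the faces not containing $e$ and
near the vertices not on $e$. Near each vertex, finite or ideal, we take
$\rho_e$ constant along the geodesics through that vertex. It is obtained by
patching partitions of unity on the links.

\subsection{Compact polyhedra}
Recall Schl\"afli's formula $2\dot V=\sum l_e\dot\theta_e$ for the volume
$V$. A polyhedron is \emph{simple} if all its vertices are trivalent. Every
variation of a compact simple polyhedron is tangent to a deformation of the
same combinatorial type.

\begin{Lemma}\label{second}
For a compact simple polyhedron,
$\sum\dot\theta_e\dot l_e=B(\dot\nu)+\sum l_e\cot\theta_e\,\dot\theta_e^2$.
\end{Lemma}

\begin{proof}
Move the $i$th plane by the one-parameter group generated by
$y\mapsto\ip y{\nu_i}\dot\nu_i-\ip y{\dot\nu_i}\nu_i$. Then
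$\ddot\nu_i=-\ip{\dot\nu_i}{\dot\nu_i}\nu_i$, and differentiating
$\cos\theta_e=\ip{\nu_i}{\nu_j}$ twice gives
$\ddot\theta_e=-q_e(\dot\nu)-\cot\theta_e\,\dot\theta_e^2$, with $q_e$
computed in the Minkowski product. In the frame moving with the $i$th plane,
$f_i$ does not change, and the side $e$ of $F_i$ moves outward with speed
$(f_j-\cos\theta_ef_i)/\sin\theta_e$. Differentiating
$\dot V=\int_{\partial R}f$ thus gives $\ddot V=\sum\int_eq_e(f)$. Now use
$2\ddot V=\sum(\dot l_e\dot\theta_e+l_e\ddot\theta_e)$ and
$q_e^G(\dot\nu)=q_e(\dot\nu)+2q_e(f)$.
\end{proof}

In the next lemma $R$ need not be simple or compact. A map
$\phi:R\to\so$ corresponds to two vector fields $u,w$ through $\phi x=u$ and
$\phi X=(u\cdot X)x+w\times X$ for $X\in T_x\h^3$. Its derivative
$d\phi(X)$ corresponds in the same way to
\[
h(X)=\nabla_Xu-w\times X,\qquad k(X)=\nabla_Xw+u\times X .
\]
Put $|d\phi|^2=|h|^2+|k|^2$, write $2\sigma_2(h)=(\tr h)^2-\tr(h^2)$, and
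define
\begin{align}
\cQ(\phi)&=2\int_R\bigl(\sigma_2(h)+\sigma_2(k)\bigr)\notag\\
&=\int_R\bigl((\dv u)^2+(\dv w)^2+|\curl u-2w|^2+|\curl w+2u|^2-|d\phi|^2\bigr).
\label{Q}
\end{align}
We say that $\phi$ \emph{extends} $\dot\nu$ if $\phi\nu_i=\dot\nu_i$ on each
$F_i$; equivalently, $u\cdot\nu=f$ and $\nu\times w=\nabla f$. We call $\phi$
\emph{regular} if it is smooth away from the vertices, $\phi$ and $r|d\phi|$
are bounded at small distance $r$ from the finite vertices, and $|d\phi|$ is
bounded in the cusps.

\begin{Lemma}\label{bochner}
Let $\dot\nu$ be a variation with $\dot\theta_e=0$ for all $e$.
\begin{enumerate}
\item[(a)] If $\phi_0$ is a regular extension of $\dot\nu$, then
$\cQ(\phi_0)\le0$, with equality only if $\dot\nu$ is trivial.
\item[(b)] If $R$ is compact, there is a regular extension with
$\cQ(\phi_0)=B(\dot\nu)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have
\begin{align*}
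2\sigma_2(h)&=2\sigma_2(\nabla u)-2w\cdot\curl u+2|w|^2,\\
2\sigma_2(k)&=2\sigma_2(\nabla w)+2u\cdot\curl w+2|u|^2 .
\end{align*}
Since the Ricci curvature is $-2$, also
$\dv(u\dv u-\nabla_uu)=2\sigma_2(\nabla u)+2|u|^2$. Hence the integrand of
$\cQ$ is the divergence of
\[
Z=(u\dv u-\nabla_uu)+(w\dv w-\nabla_ww)-2u\times w .
\]
Suppose $\phi$ extends $\dot\nu$, and let $\top$ denote the part tangent to
a face. The faces are totally geodesic, so the three terms of $Z$ have
normal components
\[
\dv^\top(fu^\top)-2u\cdot\nabla f,\qquad
2(w\cdot\nu)\dv^\top w^\top-\dv^\top\bigl((w\cdot\nu)w^\top\bigr),\qquad
2u\cdot\nabla f .
\]
As $w^\top$ is a rotated gradient, $\dv^\top w^\top=0$. Therefore
\begin{equation}\label{flux}
Z\cdot\nu=\dv^\top\bigl(fu^\top-(w\cdot\nu)w^\top\bigr).
\end{equation}

(b) Since $\dot\theta_e=0$, some $\Omega_e\in\so$ takes $\nu_i,\nu_j$ to
$\dot\nu_i,\dot\nu_j$. Then $\phi_0=\sum\rho_e\Omega_e$ is a regular
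extension. Small spheres about the vertices contribute nothing in the limit,
so \eqref{flux} and \eqref{edge} give
$\cQ(\phi_0)=\sum\int_e\bigl(q_e(f)-q_e(w\cdot\nu)\bigr)$. Expanding cross
products shows that $-q_e(w\cdot\nu)=q_e(w\times\nu)$. Since
$\dot\nu=fx+w\times\nu$, the integrand is $q_e^G(\dot\nu)$.

(a) By \eqref{flux} and (B),
\begin{equation}\label{inv}
\cQ(\phi_0+\psi)=\cQ(\phi_0),\qquad \cQ(\psi)=0
\end{equation}
for every compactly supported $\psi\in H^1$ extending the zero variation.
The fields $A=\curl w_0+2u_0$ and $A'=\curl u_0-2w_0$ are components of
$d\phi_0$, so lie in $L^2$. Let $H_0(\curl)$ be the completion of the smooth
fields with compact support in the interior of $R$, in the norm
$\|z\|_{L^2}+\|\curl z\|_{L^2}$. The Riesz representation theorem gives
$w_1\in H_0(\curl)$ with
\[
\int_R\bigl((\curl w_1+A)\cdot\curl z+(4w_1-2A')\cdot z\bigr)=0
\quad\text{for all }z\in H_0(\curl).
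\]
Put $u_1=-\frac12(\curl w_1+A)$, $u=u_0+u_1$ and $w=w_0+w_1$. Then
$\curl w=-2u$ and $\curl u=2w$, so $\dv u=\dv w=0$. In particular $u_1$ and
$w_1$ have divergence and curl in $L^2$. By \eqref{green},
\[
\int_Ru\cdot\nabla\chi=-\frac12\int_{\partial R}(\nu\times w_0)\cdot\nabla\chi
=-\frac12\int_{\partial R}\nabla f\cdot\nabla\chi=\int_{\partial R}f\chi ,
\]
so $u_1$ has zero normal trace. By (A), the map $\psi$ corresponding to
$(u_1,w_1)$ is locally $H^1$ up to the boundary, and it extends the zero
variation.

If $R$ has cusps, take compactly supported cutoffs $\chi_m$ that exhaust $R$
and have bounded gradient. By \eqref{Q}, the equation $\cQ(\chi_m\psi)=0$
bounds $d(\chi_m\psi)$ in $L^2$. Thus $d\psi\in L^2$ and
$d(\chi_m\psi)\to d\psi$ in $L^2$, and \eqref{inv} holds for $\psi$ in this
case too. With $\phi=\phi_0+\psi$, formula \eqref{Q} now gives
$\cQ(\phi_0)=\cQ(\phi)=-\int_R|d\phi|^2$. If this vanishes then $\phi$ is
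constant, and $\dot\nu$ is trivial.
\end{proof}

The point of the following estimate is that its constants do not
deteriorate when edges or faces become small.

\begin{Theorem}[Uniform Estimate]\label{uniform}
Given $n$, $V_0>0$ and $D$, there are $c,C>0$ such that every variation of a
compact simple polyhedron with at most $n$ faces, volume at least $V_0$ and
diameter at most $D$ satisfies
\[
\sum_e\dot\theta_e\dot l_e+c\|\dot\nu\|^2\le C\sum_e\frac{l_e\dot\theta_e^2}{\theta_e}.
\]
\end{Theorem}

\begin{proof}
By Lemma \ref{second} and $\cot\theta\le1/\theta$, it suffices to prove this
with $B(\dot\nu)$ in place of the first sum.

We first write $B$ as an integral over $R$, for any compact $R$. Let
$\dot\nu^\alpha$ and $G_{\alpha\beta}$ be components in Minkowski
coordinates, with summation over repeated indices. Let $Y^0,\dots,Y^3$ be
vector fields with $Y^\alpha\cdot\nu=\dot\nu^\alpha$ on $\partial R$. One
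choice is $Y_0^\alpha=\sum\rho_eY_e^\alpha$, where $Y^\alpha_e$ is the
projection to $T\h^3$ of a constant vector whose products with $\nu_i,\nu_j$
are $\dot\nu_i^\alpha,\dot\nu_j^\alpha$. Consider the field
\[
G_{\alpha\beta}\bigl(Y^\alpha\dv Y^\beta-\nabla_{Y^\alpha}Y^\beta\bigr)
+(\partial_{Y^\beta}G_{\alpha\beta})Y^\alpha .
\]
On a face, $\dot\nu$ is constant and
$(\partial_\nu G)(\dot\nu,\dot\nu)=4\ip{\dot\nu}x\ip{\dot\nu}\nu=0$. So the
normal component of this field is
$\dv^\top(G_{\alpha\beta}\dot\nu^\alpha Y^{\beta\top})$, whose integral over
$\partial R$ is $B(\dot\nu)$. The divergence theorem gives
\begin{equation}\label{reilly}
B(\dot\nu)=\int_R\Bigl(G_{\alpha\beta}\bigl(\dv Y^\alpha\dv Y^\beta
-\tr(\nabla Y^\alpha\circ\nabla Y^\beta)\bigr)+\mathcal E(Y)\Bigr).
\end{equation}
Here $\mathcal E(Y)$ is a sum of terms of type $Y\cdot\nabla Y$ and
$Y\cdot Y$, with smooth coefficients on $\h^3$ that do not depend on $R$. By
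(B), the formula holds for all $H^1$ fields with these normal traces.

We take for $Y^\alpha$ the gradient of a function with constant Laplacian
and normal derivative $\dot\nu^\alpha$. It lies in $H^1$, by (A) applied to
$Y^\alpha-Y_0^\alpha$. As $\nabla Y^\alpha$ is symmetric,
\begin{equation}\label{garding}
B(\dot\nu)=\int_R\bigl(|\dv Y|_G^2-|\nabla Y|_G^2+\mathcal E(Y)\bigr).
\end{equation}

Suppose the theorem fails. Then there are polyhedra $R_m$ and variations
$\dot\nu_m$ with
\[
B(\dot\nu_m)+\frac1m\|\dot\nu_m\|^2>m\sum l_e\dot\theta_e^2/\theta_e .
\]
By Lemma \ref{second}, adding a trivial variation does not change $B$. So we
may assume that $\dot\nu_m$ is orthogonal to the trivial variations in
$L^2(\partial R_m)$, and that its field $Y_m$ has norm $1$ in $H^1(R_m)$.
After applying isometries and passing to a subsequence, the $R_m$ have one
combinatorial type and converge, face by face, to a polyhedron $R$, which
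may have fewer faces and need not be simple. The $R_m$ are uniformly
Lipschitz. Hence the $Y_m$ extend to a bounded sequence in $H^1$ of a fixed
ball, and we may assume they converge to some $Y$, weakly in $H^1$ and
strongly in $L^2$. Also $\dot\nu_m$ is bounded in $L^2(\partial R_m)$, and
$B(\dot\nu_m)$ is bounded by \eqref{garding}. It follows that
\begin{equation}\label{limits}
\liminf B(\dot\nu_m)\ge0,\qquad \sum l_e\dot\theta_e^2/\theta_e\to0 .
\end{equation}

On a face of $R_m$ whose limit has positive area, the vector $\dot\nu_m$ is
bounded, and we may assume it converges. The limits of these faces tile
$\partial R$, and we obtain a function $\dot\nu$ that is constant on each
tile. By the Cauchy--Schwarz inequality, the other faces contribute nothing
in the limit to the integral of $\dot\nu_m$ against a smooth function. Such
integrals therefore converge to those of $\dot\nu$. The divergence theorem
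then shows that $\dot\nu$ is the normal trace of $Y$. On each face of $R$
this trace is in $H^{1/2}$, so it cannot jump across a segment. Thus
$\dot\nu$ is constant on each face: it is a variation of $R$, orthogonal to
the trivial ones.

By \eqref{limits} and Cauchy--Schwarz, the left side of \eqref{green} for
$R_m$ tends to zero. Hence $\dot\theta_e=0$ on every edge of $R$. The fields
$Y^\alpha$ are gradients, and the constants $\dv Y^\alpha_m$ converge to
$\dv Y^\alpha$. Weak lower semicontinuity in \eqref{garding} gives
$B(\dot\nu)\ge\limsup B(\dot\nu_m)\ge0$. By Lemma \ref{bochner}, $\dot\nu$ is
trivial, and so it is zero. The solution of the Neumann problem is unique,
so $Y=0$ on $R$. Now \eqref{garding} reads
$B(\dot\nu_m)=-\int_{R_m}|\nabla Y_m|_G^2+o(1)$, and \eqref{limits} forces
$\|Y_m\|_{H^1(R_m)}\to0$. This contradicts the normalization.
\end{proof}

\subsection{Ideal vertices}
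We use Steinitz' theorem that the convex Euclidean polyhedra of a given
combinatorial type with $E$ edges form a smooth manifold of dimension $E+6$,
with two components exchanged by reflection \cite{SR,RG}. A tangent vector
to this manifold gives a variation $\dot\nu$ together with velocities
$\dot v$ of vectors $v$ representing the vertices, such that
$\ip{\dot\nu_i}v+\ip{\nu_i}{\dot v}=0$ whenever $v$ lies on $F_i$.

Let $v$ be an ideal vertex, scaled so that the horosphere $\ip xv=-1$ cuts a
small Euclidean polygon from $R$, with area $a$ and sides of length $s_i$.
The position vector has second derivative $v$ along the straight lines of
this horosphere. So the two conormals at the ends of the $i$th side add up
to $s_iv$, and $\sum s_i\nu_i=2av$. By \eqref{thetadot},
\begin{equation}\label{cusp}
\sum_{e\ni v}\dot\theta_e=-\sum_is_i\ip{\dot\nu_i}v=2a\ip v{\dot v}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
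By the dimension count it is enough to show that a tangent vector with
$\dot\theta=0$ is trivial. We have $\ip v{\dot v}=0$ at finite vertices by
normalization, and at ideal ones by \eqref{cusp}. If $v$ is an end of
$e=F_i\cap F_j$, the Gram matrix of the independent vectors $v,\nu_i,\nu_j$
is therefore stationary. So some $\Omega_{v,e}\in\so$ takes them to
$\dot v,\dot\nu_i,\dot\nu_j$. For the two ends $v,v'$ of $e$, split $\rho_e$
smoothly as $\rho_{v,e}+\rho_{v',e}$, with $\rho_{v,e}=0$ near $v'$ and
$\rho_{v',e}=0$ near $v$. Then $\phi_0=\sum\rho_{v,e}\Omega_{v,e}$ extends
$\dot\nu$.

Near $v$, the derivative $d\phi_0$ involves only the differences
$\Omega_{v,e}-\Omega_{v,e'}$, and these annihilate $v$. At a finite vertex
this gives $h=O(1)$ and $k=O(1/r)$. At an ideal vertex, the difference for
two consecutive edges also annihilates the normal of their common face, so
it is an infinitesimal translation of the horospheres. At height $z$ in the
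upper half-space it has size $O(1/z)$, while $|d\rho_e|=O(z)$. Thus $h$ and
$k$ are bounded there, and $\phi_0$ is regular.

The definitions of $h$ and $k$ give
\begin{align*}
d^\nabla h(X,Y)&=Y\times k(X)-X\times k(Y),\\
d^\nabla k(X,Y)&=X\times h(Y)-Y\times h(X).
\end{align*}
Hence the $2$-form $h(X)\cdot k(Y)-h(Y)\cdot k(X)$ has exterior derivative
$-2(\sigma_2(h)+\sigma_2(k))$ times the volume form. For $X$ tangent to a
face we have $d\phi_0(X)\nu=0$, so $h(X)$ is tangent and $k(X)$ is normal.
The form therefore vanishes on the faces. Its integral is $O(r)$ over small
spheres about finite vertices, and $O(z^{-2})$ over cross sections of cusps.
By Stokes' theorem $\cQ(\phi_0)=0$, and Lemma \ref{bochner}(a) applies.
\end{proof}

\section{Rigidity of hyperbolic polyhedra}\label{sec-rig}

\subsection{Relaxed angles}
Let $T$ be a simplicial triangulation of $\Sph^2$ with $n$ vertices and edge
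set $E$. Let $\cP_T$ be the space of compact simple polyhedra dual to $T$,
with labelled faces, modulo isometries. It is a manifold of dimension
$3n-6=|E|$. For $p\ge1$ define $\Theta:\cP_T\to(0,\infty)^E$ by
\begin{equation}\label{relax}
\Theta_e=\theta_e\Bigl(1+\frac1{l_e}\Bigr)^{1/p},\qquad\text{so that}\qquad
\frac{\dot\Theta_e}{\Theta_e}=\frac{\dot\theta_e}{\theta_e}
-\frac{\dot l_e}{p\,l_e(1+l_e)} .
\end{equation}
Let $\cU(V_0,D)\subset\cP_T$ be the set where $\vol\ge V_0$ and
$\diam\le D$. Put $p_0(V_0,D)=2C+1$, with $C$ from Theorem \ref{uniform}.

\begin{Lemma}\label{cover}
Let $p\ge p_0(V_0,D)$. Then $\Theta$ is a local diffeomorphism at every
point of $\cU(V_0,D)$, and the preimage in $\cU(V_0,D)$ of a compact subset
of $(0,\pi)^E$ is compact.
\end{Lemma}

\begin{proof}
If $\dot\Theta=0$, then
$\dot\theta_e\dot l_e=p(1+l_e)l_e\dot\theta_e^2/\theta_e$, and
Theorem \ref{uniform} gives $\|\dot\nu\|=0$. This proves the first claim.

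For the second, take a sequence in the preimage. We may assume that its
planes and vertices converge, so that the polyhedra converge to a polyhedron
$R$ and the $i$th faces converge to convex sets $F_i$. By \eqref{relax}, for
each edge $ij$ of $T$ the limits of $l_{ij}$ and $\theta_{ij}$ are both
positive or both zero. Call the edge \emph{live} in the first case. A live
edge converges to a segment in an edge of $R$. At any other edge the two
limiting planes coincide. For each vertex, edge or face $\sigma$ of $R$, let
$W_\sigma$ be the set of $i$ whose limiting plane meets $R$ exactly in
$\sigma$.

Let $\sigma$ be a face, and suppose $i\in W_\sigma$ has a live edge. In the
Klein model, the outward conormals of the sides of the $i$th face, weighted
by their Euclidean lengths, sum to zero. In the limit only live edges
contribute, and their conormals point out of $\sigma$. Hence they do not all
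lie on one line, and $F_i$ is two-dimensional. Its boundary consists of live
edges, so $F_i=\sigma$. Distinct faces of a polyhedron do not overlap, so
this happens for at most one $i$, which we call $i_\sigma$. All other
members of $W_\sigma$ have all their neighbors in $W_\sigma$. Since $T$ is
$3$-connected and $R$ has at least four faces, $W_\sigma=\{i_\sigma\}$.

If $\sigma$ is a vertex, members of $W_\sigma$ have no live edges, so
$W_\sigma$ has no neighbors outside itself. If $\sigma$ is an edge, between
faces $\tau$ and $\tau'$, the only possible outside neighbors of $W_\sigma$
are $i_\tau$ and $i_{\tau'}$. In both cases $W_\sigma$ is empty, again by
$3$-connectivity. So $R$ has $n$ faces and every edge of $T$ is live. As $T$
is a maximal planar graph, $R\in\cP_T$.
\end{proof}

Next we control the volume. We have $l_e=L(\theta_e/\Theta_e)$, where
$L(y)=y^p/(1-y^p)$. Define
\[
J=\vol-\frac12\sum_e\int_0^{\theta_e}L(x/\Theta_e)\,dx .
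\]
By Schl\"afli's formula, the terms in $\dot\theta_e$ cancel in $\dot J$.
Hence \emph{$J$ does not decrease along a path on which no $\Theta_e$
decreases}. Substituting $l=L(x/\Theta_e)$ in the integral gives
\begin{equation}\label{J}
\vol-\frac\pi{2p}\sum_e\log(1+l_e)\le J\le\vol .
\end{equation}

\begin{Lemma}\label{stable}
Let $p\ge p_0(V_0,D)$. Let $R_\tau$, $0\le\tau\le\tau_1\le1$, be a smooth
path in $\cU(V_0,D)$ with $\dot\Theta_e/\Theta_e=b_e$, where the $b_e$ are
constants in $[0,\beta]$. Put $m(\tau)=\sum l_e\theta_eb_e$. Then, after
applying isometries, the symmetric difference of $R_\tau$ and $R_0$ has
volume at most $C_1\sqrt{m(0)}$. The constant $C_1$ depends only on
$n,V_0,D,\beta$, and not on $p$.
\end{Lemma}

\begin{proof}
Put $a_e=\dot\theta_e/\theta_e$, so that
$\dot l_e=p\,l_e(1+l_e)(a_e-b_e)$. By Theorem \ref{uniform},
\begin{align*}
\dot m&=\sum\dot\theta_e\dot l_e-p\sum l_e\theta_e(1+l_e)(a_e-b_e)^2
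+\sum l_e\theta_ea_eb_e\\
&\le-c\|\dot\nu\|^2+\sum l_e\theta_e\bigl(Ca_e^2+a_eb_e-p(a_e-b_e)^2\bigr)\\
&\le-c\|\dot\nu\|^2+(2C+2)\beta m .
\end{align*}
Since $m\ge0$, we get $c\int\|\dot\nu\|^2d\tau\le e^{(2C+2)\beta}m(0)$.
Choose the isometries so that the minimum defining $\|\dot\nu\|$ is always
attained at $\Omega=0$. The volume of the symmetric difference then grows at
a rate at most
$\int_{\partial R}|f|\le\operatorname{area}(\partial R)^{1/2}\|\dot\nu\|$,
and the area is bounded in terms of $D$.
\end{proof}

\subsection{The Gauss image and necks}
The Gauss image $X(R)$ of a compact polyhedron is the sphere obtained by
gluing, for all vertices, the spherical polygons of outward unit normals to
the support planes there. Its one-skeleton is the dual graph of $R$, with
edge lengths $\theta_e$. The angles of its cells at the vertex $i$ are the
exterior angles of $F_i$. Its cone angles and the lengths of its closed
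geodesics exceed $2\pi$ (\cite[Theorem 5]{HRS}, proved in \cite{HR}), so it
is a CAT(1) space \cite{BH}. In particular its edges are the unique shortest
paths between their ends.

A map is \emph{short} if it is $1$-Lipschitz. Besides the basic facts in
\cite{BH} we use three comparison theorems.

\emph{Majorization} (Reshetnyak; see \cite{AKP}). A rectifiable closed curve
in a CAT(0) space is the length-preserving image of the boundary of a convex
region in $\E^2$, under a short map of that region. The same holds in a
CAT(1) space, with $\Sph^2$ for $\E^2$, if the length is less than $2\pi$.
Such a curve thus lies in a ball of radius less than $\pi/2$.

\emph{Extension} (\cite{LS}, \cite[Theorem 5.1]{AKP}). A short map from a
subset of a round sphere of radius at most $1$ to a closed ball of radius
less than $\pi/2$ in a complete CAT(1) space extends to a short map of the
whole sphere into that ball.

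\emph{Quadrilateral inequality} (\cite[Proposition 2.4]{Stu}). In a CAT(0)
space,
\begin{equation}\label{quad}
|x'y|^2+|xy'|^2\le|xy|^2+|x'y'|^2+2|xx'|\,|yy'| .
\end{equation}
We apply it in the Euclidean cone over a CAT(1) space. This cone is CAT(0),
and $|xy|^2=2-2\cos d(x,y)$ for points $x,y$ of the base with
$d(x,y)\le\pi$.

Consider a graph with positive edge weights $\Theta$, and a cycle $\gamma$
in it. Let $S$ be the round sphere whose equator has length
$\Theta(\gamma)=\sum_{e\in\gamma}\Theta_e$. We say that $\gamma$ is
\emph{equatorial} if there is a map $g$ from the vertices of the graph to
$S$ such that $d(g(i),g(j))\le\Theta_{ij}$ for all edges, and $\gamma$ goes
once around the equator with each edge $e$ spanning an arc of length
$\Theta_e$. No path in the graph can then be a shortcut between two vertices
of $\gamma$. A \emph{neck} is an equatorial cycle of weight exactly $2\pi$.

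\begin{Lemma}\label{diameter}
Let $\cK\subset(0,\pi/2)^E$ be a compact set of weights on $T$ that have no
necks. There is a $D$, independent of $p\ge1$, such that every $R\in\cP_T$
with $\Theta(R)\in\cK$ has diameter at most $D$.
\end{Lemma}

\begin{proof}
Suppose that $\diam R_m\to\infty$ and $\Theta(R_m)\to\Theta\in\cK$, where
$p$ may depend on $m$. The number of vertices is fixed, so a longest segment
in $R_m$ contains a point whose distance from every vertex tends to
infinity. Center the Klein model there. Along a subsequence, the segments
converge to a diameter of the ball and the vertices converge to points at
infinity. Now move the center along the segment, by a distance tending to
infinity sufficiently slowly. Then every vertex converges to one of the two
ends of the diameter, and both ends occur.

The plane through the center perpendicular to this diameter cuts $R_m$ in a
polygon that shrinks to a point. We may assume that the edges it crosses
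form a fixed cycle $\gamma$ of $T$. These edges converge to the diameter.
Hence $l_e\to\infty$ and $\theta_e\to\Theta_e$ for $e\in\gamma$, and the
exterior angles of the polygon also tend to the $\Theta_e$. By Gauss--Bonnet,
$\Theta(\gamma)=2\pi$. The plane cuts each face $F_i$ with $i\in\gamma$ into
two parts, each with two angles $\pi/2+o(1)$ at the cut. By Gauss--Bonnet
again, the other exterior angles of either part add up to at least
$\pi-o(1)$. So the angle of $\gamma$ at $i$ in $X(R_m)$ is at least
$\pi-o(1)$ on both sides.

Let $X$ be an ultralimit of the $X(R_m)$. It is a complete CAT(1) space, and
contains images of the vertices of $T$ with $d(i,j)\le\Theta_{ij}$ for all
edges. By the law of cosines, $\gamma$ becomes a closed local geodesic of
length $2\pi$, which is an isometrically embedded circle. The cone over this
circle is a flat plane in the cone over $X$. Let $x'$ denote the point of
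that plane nearest to $x$. Since $|xy'|^2\ge|xx'|^2+|x'y'|^2$, and likewise
with $x$ and $y$ exchanged, \eqref{quad} gives
\[
|x'y'|^2+(|xx'|-|yy'|)^2\le|xy|^2 .
\]
For $x\in X$ the point $(x',|xx'|)\in\E^2\times\R$ has norm $1$. So
$x\mapsto(x',|xx'|)$ is a short map from $X$ to $\Sph^2$ that takes $\gamma$
isometrically to the equator. Thus $\Theta$ has a neck, a contradiction.
\end{proof}

\begin{Lemma}\label{taut}
Let $R$ be any compact polyhedron, and weight its dual graph by the angles
$\theta_e$. An equatorial cycle of weight less than $2\pi$ bounds a cell of
$X(R)$.
\end{Lemma}

\begin{proof}
Let $\gamma$ be such a cycle, with map $g$ to the sphere $S$, and suppose it
bounds no cell of $X=X(R)$. It has no chord, since a chord would be a
shortcut. It lies in a closed ball $U\subset X$ of radius less than $\pi/2$.
The ball is contractible, so it contains one of the two discs bounded by
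$\gamma$. Let $I$ be the set of vertices interior to this disc. It is
nonempty.

\emph{Step 1: equilibrium at a vertex $i\in I$.} Majorize $\partial F_i$ by a
convex Euclidean polygon. This polygon has the same side lengths $l_{ij}$,
and its exterior angles are at most those of $F_i$. So there is a short map
from the circle of directions of $X$ at $i$ to the unit circle, taking the
direction of the edge $ij$ to the outer normal $n_j$ of the corresponding
side. Since $\sum_jl_{ij}n_j=0$, the angles in $X$ at $i$ satisfy
\begin{equation}\label{balance}
\sum_jl_{ij}\cos\angle(\zeta,ij)\le0\quad\text{for every direction }\zeta,
\qquad
\sum_{j,k}l_{ij}l_{ik}\cos\angle(ij,ik)<0 .
\end{equation}
The second inequality is strict because the exterior angles of $F_i$ add up
to more than $2\pi$, so that one of them has strictly decreased.

Write $[x,y]=\cos d(x,y)$, $\omega_{ij}=l_{ij}/\sin\theta_{ij}$ and
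$m_i=\sum_j\omega_{ij}\cos\theta_{ij}$. For $y\in U\setminus\{i\}$, the
CAT(1) law of cosines gives
\[
[y,j]\le\cos\theta_{ij}\,[y,i]+\sin\theta_{ij}\sin d(y,i)\cos\angle(iy,ij).
\]
(This holds trivially if the triangle has perimeter at least $2\pi$.) By
\eqref{balance},
\begin{equation}\label{super}
\sum_j\omega_{ij}[y,j]\le m_i\,[y,i]\qquad(y\in U,\ i\in I).
\end{equation}

\emph{Step 2: the vertices of $I$ cannot move.} The map from the equator of
$S$ to $U$ that parametrizes $\gamma$ by arc length is short. Extend it to a
short map $\Phi:S\to U$, and put $i'=\Phi(g(i))$. Then $i'=i$ on $\gamma$,
and $d(i',j')\le\theta_{ij}$ for all edges. We claim that $i'=i$ on $I$.

Let $\delta_i^2=2-2[i',i]$. Inequality \eqref{quad} reads
\[
[i',j']-[i,j]\le\delta_i\delta_j+([i',j]-[i,j])+([j',i]-[j,i]).
\]
Multiply by $\omega_{ij}$ and sum over the edges with an end in $I$. Using
\eqref{super} with $y=i'$, we obtain
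\[
0\le\sum_{ij}\omega_{ij}([i',j']-[i,j])
\le\sum_{ij}\omega_{ij}\delta_i\delta_j-\frac12\sum_{i\in I}m_i\delta_i^2 .
\]
Let $u_i=[o,i]>0$, where $o$ is the center of $U$. By \eqref{super} with
$y=o$, the right side is at most
\[
-\frac12\sum_{ij}\omega_{ij}u_iu_j
\Bigl(\frac{\delta_i}{u_i}-\frac{\delta_j}{u_j}\Bigr)^2 .
\]
So $\delta_i/u_i$ is constant along these edges. It vanishes on $\gamma$,
and hence on $I$.

\emph{Step 3.} Fix $i\in I$. For each neighbor $j$, the short map $\Phi$
takes $g(i),g(j)$ to $i,j$, and $d(g(i),g(j))\le\theta_{ij}=d(i,j)$. So
$\Phi$ takes a shortest arc from $g(i)$ to $g(j)$ isometrically onto the
edge $ij$. Let $t_j$ be the unit tangent of this arc at $g(i)$. As $\Phi$ is
short, $t_j\cdot t_k\le\cos\angle(ij,ik)$. Now \eqref{balance} gives
$|\sum_jl_{ij}t_j|^2<0$, which is absurd.
\end{proof}

\subsection{A triangulation without necks}\label{sec-T}
Let $P_t$, $0\le t\le1$, be a path of compact polyhedra of one combinatorial
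type. Let $\Gamma$ be the dual cell decomposition, and $\theta(t)$ the vector
of exterior angles of $P_t$. We fix some constants.

Choose $\Lambda\ge2$ with $\Lambda\theta_e(t)\ge\pi$ for all $e$ and $t$, and
put $A=\Lambda\pi$. A convex spherical polygon in an open hemisphere has
interior points at distance less than $\pi/2$ from all its points, and these
form an open convex set. So we can choose an interior point $o_v(t)$ in each
cell $v$ of $X(P_t)$, continuously in $t$, and a number $r_0<\pi/2$, such
that the cell lies within distance $r_0$ of $o_v(t)$. Let $n_0$ be the
largest number of sides of a cell, and put $K=n_0A+\tan r_0$. Choose
integers $N\ge100A$ and $M\ge100K^2$, and put $r=K/M$.

The triangulation $T$ is obtained from $\Gamma$ by stellar subdivisions,
made one at a time in a fixed order. First add an \emph{apex} in each cell.
Next divide each edge of $\Gamma$ into $N$ parts; the vertices now on the
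one-skeleton of $\Gamma$ have \emph{level} $0$. Then, for $k=1,\dots,M-1$ in
turn, subdivide each edge from an apex to a vertex of level $k-1$ by a vertex
of level $k$. Each cell of $\Gamma$ now carries a polar grid. It has a
\emph{ring} at each level, \emph{radial} edges between consecutive levels
and from level $M-1$ to the apex, and one \emph{diagonal} in each
quadrilateral.

Given numbers $a_e\in(0,A]$ on the edges of $\Gamma$, define weights $W(a)$
on $T$. A ring edge at level $k$ that lies over the edge $e$ of $\Gamma$ has
weight $(1-k/M)a_e/N$. Radial edges have weight $r$, and diagonals have
weight $1/10$. Each cell has thus become a long thin cone.

\begin{Lemma}\label{noneck}
The weights $W(a)$ have no neck if $a=\lambda\theta(t)$ with
$1<\lambda\le\Lambda$, or if $\pi\le a_e\le A$ for all $e$.
\end{Lemma}

\begin{proof}
Let $\gamma$ be a neck, with map $g$ to $\Sph^2$. The boundary of each cell
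satisfies $a(\partial v)/M\le n_0A/M\le r$. The cycle $\gamma$ contains no
diagonal, since two sides of its quadrilateral would be a shortcut. It
contains no apex, since the ring at level $M-1$ has weight at most $r$ and
would provide a shortcut.

Suppose that a closed edge path $\gamma'$ is obtained by pushing all or part
of $\gamma$ one level across a row of quadrilaterals. Join the images under
$g$ of its consecutive vertices by shortest arcs. The vertices are within
$r$ of the equator, so the resulting curve stays within $2r$ of it. The
image of each quadrilateral lies in a small disc missing the poles, so the
curve winds once around the axis. Therefore
\begin{equation}\label{push}
W(\gamma')\ge2\pi\cos2r\ge2\pi-4\pi r^2 .
\end{equation}

If $\gamma$ is a ring, of any level including $0$, then
$a(\partial v)\ge2\pi$ and the level is at most $M-2$. The next ring has
weight at most $2\pi-2\pi/M$. This contradicts \eqref{push}, because
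$M>2K^2$.

Suppose $\gamma$ is not a ring, and its highest level $k$ is positive. Then
$\gamma$ contains an arc of a ring of level $k$, entered and left by radial
edges from level $k-1$. Replace this arc and the two radial edges by the
parallel arc at level $k-1$. The weight drops by at least
$2r-a(\partial v)/M\ge r$. This contradicts \eqref{push}, because
$r<1/(4\pi)$.

Hence $\gamma$ is a cycle of $\Gamma$ that bounds no cell, and
$a(\gamma)=2\pi$. This is impossible if all $a_e\ge\pi$. If
$a=\lambda\theta(t)$, shrink the sphere by the factor $1/\lambda$. Then
$\gamma$ is an equatorial cycle of weight $2\pi/\lambda$ in the dual graph
of $P_t$, contrary to Lemma \ref{taut}.
\end{proof}

\begin{Lemma}\label{bevel}
There are constants $\beta$ and $C_2$ with the following property. For each
$\eta\in(0,1)$ there is a path $\tilde P_t$ in $\cP_T$, with
$\tilde P_t\subset P_t$ and $\vol(P_t\setminus\tilde P_t)\le\eta$, such that
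the numbers
\[
\bar b_e=\log\frac{W_e((1+\eta)\theta(t))}{\theta_e(\tilde P_t)}
\]
satisfy $0<\bar b_e\le\beta$ and
$\sum l_e(\tilde P_t)\theta_e(\tilde P_t)\bar b_e\le C_2\eta$.
\end{Lemma}

\begin{proof}
We first draw $T$ on $X(P_t)$. Put the apexes at the $o_v(t)$, and divide
the edges of $\Gamma$ equally. Define $s_k$ in $[0,1]$ by
$\sin(s_kr_0)=(1-k/M)\sin r_0$. Obtain the ring at level $k$ from the
vertices of level $0$ by contracting distances from $o_v(t)$ by the factor
$s_k$. On the ball of radius $r_0$ this contraction has Lipschitz constant
$\sin(s_kr_0)/\sin r_0=1-k/M$. Radial edges have length at most
$(s_k-s_{k+1})r_0\le\tan r_0/M<r$. So every edge $e$ of $T$ has length at
most $W_e(\theta(t))$, with equality at level $0$ and strict inequality for
radial edges and diagonals. These lengths have a positive lower bound
independent of $t$.

Each vertex of $T$ is now the normal of a support plane of $P_t$. When it is
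introduced, it is a positive combination of the vertices of the cell or edge
being subdivided. Starting from $P_t$, carry out the dual operations in the
same order. Take that combination of the normals of the current polyhedron,
push the resulting support plane slightly inward, and cut off the vertex or
edge that it touches. If each cut is shallow enough, this performs the
stellar subdivision, for all $t$ at once and continuously in $t$. We obtain
a path $\tilde P_t$ in $\cP_T$.

As the depths of the cuts tend to zero, $\tilde P_t$ tends to $P_t$ and its
angles tend to the lengths in our drawing, uniformly in $t$. A face of
positive level, or an apex face, shrinks to a vertex of $P_t$. So for
shallow cuts we have $0<\bar b_e\le\beta$ for all $e$, with $\beta$
independent of $\eta$; we have $\bar b_e\le2\eta$ for edges at level $0$;
and $l_e\le\eta$ for all other edges. The last claim follows.
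\end{proof}

\subsection{Compact polyhedra}

\begin{Theorem}[Compact Uniqueness]\label{compact}
Two compact polyhedra $P,Q$ with the same combinatorial type and the same
dihedral angles are congruent as subsets of $\h^3$.
\end{Theorem}

\begin{proof}
After reflecting $Q$ if necessary, we can join $P_0=P$ to $P_1=Q$ by a path
$P_t$ of compact polyhedra of the same type. Indeed, shrink both toward the
origin of the Klein model and use a small copy of a path given by Steinitz'
theorem. We have $\theta(0)=\theta(1)$. Construct $T$ and $W$ as in
\S\ref{sec-T}, and make the following choices in order.

1. Choose $V_0>0$ and $D_0$ with $\vol P_t>2V_0$ and $\diam P_t<D_0-1$ for
all $t$. There is an $\epsilon_0>0$ such that a convex set has diameter less
than $D_0$ if its symmetric difference with some $P_t$ has volume less than
$\epsilon_0$. Let $C_1$ be given by Lemma \ref{stable} for
$V_0,D_0,\beta$.

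2. Take any $\eta\in(0,1)$ so small that $\eta<V_0$ and
$\epsilon(\eta):=C_1\sqrt{C_2\eta}+\eta<\epsilon_0$. Let $\tilde P_t$ be
given by Lemma \ref{bevel}.

3. Let $\cK$ consist of the weights $W(\lambda\theta(t))$ with
$1+\eta\le\lambda\le\Lambda$, and the weights $W(a)$ with $\pi\le a_e\le A$.
By Lemma \ref{noneck}, Lemma \ref{diameter} applies to $\cK$ and gives a
bound $D$. We may take $D\ge D_0$.

4. Take $p$ at least $p_0(V_0,D_0)$ and $p_0(V_0,D+1)$. By \eqref{relax} and
\eqref{J}, we may also take it so large that
$\Theta_e(\tilde P_t)<W_e((1+\eta)\theta(t))$ and $J(\tilde P_t)>V_0$ for
all $e$ and $t$.

Define weights $\Theta(t,s)$, for $0\le s\le3$, in three stages. For
$0\le s\le1$, go from $\Theta(\tilde P_t)$ to $W((1+\eta)\theta(t))$, with
the logarithm of each weight linear in $s$. For $1\le s\le2$, go linearly to
$W(\Lambda\theta(t))$. For $2\le s\le3$, go linearly to $W(A,\dots,A)$. This
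family is continuous, each weight is nondecreasing in $s$, and
$\Theta(t,s)\in\cK$ for $s\ge1$.

For fixed $t$, we lift $s\mapsto\Theta(t,s)$ to a path $R(t,s)$ in $\cP_T$
starting at $\tilde P_t$. As long as the lift exists, the monotonicity of
$J$ gives $\vol R(t,s)>V_0$. In the first stage the logarithmic rates
satisfy $0<b_e\le\bar b_e$. So while the diameter is at most $D_0$,
Lemmas \ref{stable} and \ref{bevel} give, after an isometry,
\begin{equation}\label{close}
\vol\bigl(R(t,s)\mathbin{\triangle}P_t\bigr)\le\epsilon(\eta)\qquad(s\le1).
\end{equation}
Hence the diameter never reaches $D_0$ in that stage. In the later stages it
is at most $D$. The lift therefore stays in the interior of
$\cU(V_0,D+1)$, and by Lemma \ref{cover} it exists for all $s\le3$.

Since $\Theta$ is a local diffeomorphism there, lifts are unique and
$R(t,s)$ is continuous in $(t,s)$. The weights $\Theta(t,3)$ do not depend
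on $t$, so neither does $R(t,3)$. For $s\ge1$ we have
$\Theta(0,s)=\Theta(1,s)$. Thus $R(0,s)$ and $R(1,s)$ are lifts of the same
path on $[1,3]$ that agree at $s=3$, and so $R(0,1)=R(1,1)$. By
\eqref{close}, some isometric copy of $P$ differs from $Q$ by a set of
volume at most $2\epsilon(\eta)$. Let $\eta\to0$. The isometries stay in a
compact set, and any limit of them takes $P$ to $Q$.
\end{proof}

\subsection{Polyhedra of finite volume}

\begin{proof}[Proof of Theorem \ref{main}]
Label the faces and edges of $P$ and $Q$ by the given equivalence, and let
$\theta$ be their common vector of exterior angles. Choose vectors
$\theta'\to\theta$ with pairwise distinct entries and with
$\theta'_e<\theta_e$ for all $e$. By Theorem \ref{local} there are Euclidean
polyhedra $P'\to P$ and $Q'\to Q$ of the same type, with hyperbolic exterior
angles $\theta'$.

Let $v$ be an ideal vertex of $P$. Among Euclidean polyhedra near $P$, those
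with $v$ on the sphere form a smooth hypersurface, on which
$\sum_{e\ni v}\theta_e=2\pi$. By \eqref{cusp}, this sum is less than $2\pi$
exactly on the side where $v$ is finite. So $P'$ is compact, and likewise
$Q'$. By Theorem \ref{compact} they are congruent. Their angles are pairwise
distinct, so the congruence takes each edge, and hence each face, to the one
with the same label. Thus the face normals of $P'$ and $Q'$ have the same
Gram matrix. In the limit, so do those of $P$ and $Q$. The normals span
Minkowski space, so there is an isometry that takes each face of $P$ to the
corresponding face of $Q$.
\end{proof}

\section{Acknowledgments}

Several ideas used here come from earlier work. The identity behind
Lemma \ref{bochner} is a form of the Bochner formula that Hodgson and
Kerckhoff \cite{HK} applied to cone-manifolds, and that underlies
\cite{MM,We}. Formula \eqref{reilly} is a vector-valued version of Reilly's
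\cite{Re}. The degeneration along a closed geodesic of length $2\pi$ in
Lemma \ref{diameter} is the one found by Hodgson and Rivin \cite{HR}. The
use of $3$-connectivity in Lemma \ref{cover} follows Tutte \cite{Tu}, and
Step 2 of Lemma \ref{taut} adapts Connelly's stress-energy argument
\cite{Co}. Deforming by decreasing the interior angles is the method of
Kojima \cite{Ko} for cone-manifolds and of Belletti \cite{Be1} for
polyhedra. The relaxed angles were suggested by barrier methods in
optimization.

\begin{thebibliography}{99}
\bibitem{AKP} S. Alexander, V. Kapovitch and A. Petrunin, \emph{Alexandrov
meets Kirszbraun}, arXiv:1012.5636.
\bibitem{An} E. M. Andreev, \emph{On convex polyhedra in Lobachevskii
spaces}, Mat. Sb. \textbf{81} (1970), 445--478; \emph{On convex polyhedra of
finite volume in Lobachevskii space}, Mat. Sb. \textbf{83} (1970), 256--260.
\bibitem{BB} X. Bao and F. Bonahon, \emph{Hyperideal polyhedra in hyperbolic
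3-space}, Bull. Soc. Math. France \textbf{130} (2002), 457--491.
\bibitem{Be1} G. Belletti, \emph{The maximum volume of hyperbolic
polyhedra}, Trans. Amer. Math. Soc. \textbf{374} (2021), 1125--1153.
\bibitem{Be2} G. Belletti, \emph{The volume conjecture for polyhedra implies
the Stoker conjecture}, Geom. Dedicata \textbf{217} (2023), no. 77.
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999, Chapters II.1--II.5.
\bibitem{Co} R. Connelly, \emph{Rigidity and energy}, Invent. Math.
\textbf{66} (1982), 11--33.
\bibitem{Di} R. D\'iaz, \emph{Non-convexity of the space of dihedral angles
of hyperbolic polyhedra}, C. R. Acad. Sci. Paris S\'er. I \textbf{325}
(1997), 993--998.
\bibitem{HK} C. D. Hodgson and S. P. Kerckhoff, \emph{Rigidity of hyperbolic
cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom.
\textbf{48} (1998), 1--59.
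\bibitem{HR} C. D. Hodgson and I. Rivin, \emph{A characterization of compact
convex polyhedra in hyperbolic 3-space}, Invent. Math. \textbf{111} (1993),
77--111.
\bibitem{HRS} C. D. Hodgson, I. Rivin and W. D. Smith, \emph{A
characterization of convex hyperbolic polyhedra and of convex polyhedra
inscribed in the sphere}, Bull. Amer. Math. Soc. \textbf{27} (1992),
246--251.
\bibitem{Ko} S. Kojima, \emph{Deformations of hyperbolic 3-cone-manifolds},
J. Differential Geom. \textbf{49} (1998), 469--516.
\bibitem{LS} U. Lang and V. Schroeder, \emph{Kirszbraun's theorem and metric
spaces of bounded curvature}, Geom. Funct. Anal. \textbf{7} (1997),
535--560.
\bibitem{MM} R. Mazzeo and G. Montcouquiol, \emph{Infinitesimal rigidity of
cone-manifolds and the Stoker problem for hyperbolic and Euclidean
polyhedra}, J. Differential Geom. \textbf{87} (2011), 525--576.
\bibitem{Mi} M. Mitrea, \emph{Dirichlet integrals and Gaffney--Friedrichs
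inequalities in convex domains}, Forum Math. \textbf{13} (2001), 531--567.
\bibitem{Mo} G. Montcouquiol, \emph{Deformations of hyperbolic convex
polyhedra and cone-3-manifolds}, Geom. Dedicata \textbf{166} (2013),
163--183.
\bibitem{Re} R. C. Reilly, \emph{Applications of the Hessian operator in a
Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.
\bibitem{RG} J. Richter-Gebert, \emph{Realization spaces of polytopes},
Lecture Notes in Math., vol. 1643, Springer, 1996.
\bibitem{Ri} I. Rivin, \emph{A characterization of ideal polyhedra in
hyperbolic 3-space}, Ann. of Math. \textbf{143} (1996), 51--70.
\bibitem{Ro} M. Rousset, \emph{Sur la rigidit\'e de poly\`edres
hyperboliques en dimension 3: cas de volume fini, cas hyperid\'eal, cas
fuchsien}, arXiv:math/0211280.
\bibitem{Sc} J.-M. Schlenker, \emph{Dihedral angles of convex polyhedra},
Discrete Comput. Geom. \textbf{23} (2000), 409--417.
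\bibitem{SR} E. Steinitz and H. Rademacher, \emph{Vorlesungen \"uber die
Theorie der Polyeder}, Springer, 1934.
\bibitem{St} J. J. Stoker, \emph{Geometrical problems concerning polyhedra
in the large}, Comm. Pure Appl. Math. \textbf{21} (1968), 119--168.
\bibitem{Stu} K.-T. Sturm, \emph{Probability measures on metric spaces of
nonpositive curvature}, Contemp. Math. \textbf{338} (2003), 357--390.
\bibitem{Tu} W. T. Tutte, \emph{How to draw a graph}, Proc. London Math.
Soc. \textbf{13} (1963), 743--767.
\bibitem{WX} J. Wang and Z. Xie, \emph{On Gromov's flat corner domination
conjecture and Stoker's conjecture}, arXiv:2203.09511.
\bibitem{We} H. Weiss, \emph{The deformation theory of hyperbolic
cone-3-manifolds with cone-angles less than $2\pi$}, Geom. Topol.
\textbf{17} (2013), 329--367.
\bibitem{Wi} M. Winter, \emph{A short polyhedral proof of the infinitesimal
Stoker conjecture}, arXiv:2609.14645.
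\end{thebibliography}
\end{document}
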